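\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{plan*}{Plan of the paper}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
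\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\av}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{The KPZ equation for the phase of a noisy oscillatory medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a one-dimensional reaction-diffusion system with a stable homogeneous oscillation, driven by weak space-time white noise, and prove that its phase converges to the solution of the KPZ equation. Apart from smoothness and linear stability, nothing is assumed about the coefficients. In particular, the result covers the stochastic complex Ginzburg--Landau equation, the basic model of a driven-dissipative condensate, throughout its Benjamin--Feir--Newell stable range. The proof combines a normal form transformation with two devices from [G.~Cannizzaro, K.~Matetski, Space-time discrete KPZ equation]: twisted products, and the use of a Green's function as a rescaled test function.
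\end{abstract}

\tableofcontents

\section{Introduction}

An oscillatory medium is a continuum of identical oscillators coupled by diffusion. In one space dimension and in the presence of weak noise, it is described by the system
\begin{equation}\label{e:RD}
\partial_t u=D\,\partial_x^2u+f(u)+\eps\,\sigma(u)\,\xi\;.
\end{equation}
Here $u$ takes values in $\R^n$, $D$ is a constant matrix, the maps $f:\R^n\to\R^n$ and $\sigma:\R^n\to\R^{n\times d}$ are smooth, $\xi$ is an $\R^d$-valued space-time white noise, and the equation is understood in It\^o's sense. We suppose that the ODE $\dot z=f(z)$ has an attracting periodic orbit $\gamma$.

Perturbations transversal to the orbit decay quickly, while perturbations along it do not. One therefore expects $u(t,x)\approx\gamma(t+h(t,x))$ with a slowly varying \emph{phase} $h$. Without noise, Kuramoto's formal reduction \cite{Kur84} gives a viscous Hamilton--Jacobi equation for $h$. With noise, it was predicted in \cite{BGHJM90,GMSB93} that $h$ obeys the equation of Kardar, Parisi and Zhang \cite{KPZ86},
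\begin{equation}\label{e:KPZ}
\partial_th=\nu\,\partial_x^2h+\lambda\,(\partial_xh)^2+\varsigma\,\xi\;,
\end{equation}
where $\xi$ is now scalar. This prediction underlies the physical theory of coherence in driven-dissipative condensates \cite{ASCDT15,HSAD15}, and the resulting KPZ scaling has been observed in a one-dimensional polariton condensate \cite{Fon22}. To our knowledge, \eqref{e:KPZ} has not been derived rigorously from any system of the form \eqref{e:RD}.

Our purpose is to give such a derivation under the natural stability hypothesis. Let $\omega>0$ be the minimal period of $\gamma$, put $\bS=\R/\omega\Z$, and write $\overline g$ for the mean of a function $g$ on $\bS$. Let $J(\vt)$ be the Jacobian of $f$ at $\gamma(\vt)$. A perturbation with wave number $k\in\R$ solves, to first order,
\begin{equation}\label{e:Floquet}
\dot v=\bigl(J(t)-k^2D\bigr)v\;.
\end{equation}
If $1$ is a simple Floquet multiplier at $k=0$, there is a unique periodic row vector $\psi$ with $\dot\psi=-\psi J$ and $\psi\dot\gamma=1$. We then set
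\begin{equation}\label{e:Coeff}
\nu=\overline{\psi D\dot\gamma}\;,\qquad \lambda=\overline{\psi D\ddot\gamma}\;,\qquad \varsigma^2=\overline{|\psi\,\sigma(\gamma)|^2}\;.
\end{equation}

\begin{assumption}\label{a:Stable}
The eigenvalues of $D$ have positive real parts. For $k=0$, the number $1$ is an algebraically simple Floquet multiplier of \eqref{e:Floquet} and the other multipliers lie in the open unit disc. For $k\neq0$, all multipliers lie in the open unit disc. Finally, $\nu>0$.
\end{assumption}

Let $\CB$ be the basin of attraction of $\gamma$ and $\Theta:\CB\to\bS$ the asymptotic phase. This map is smooth, and solutions of the ODE satisfy $|z(t)-\gamma(t+\Theta(z(0)))|\le Ce^{-ct}$, uniformly over $z(0)$ in compact subsets of $\CB$ \cite{Guc75}.

Put $\beta=\lambda/\nu$ and $\T=\R/\Z$. When $\lambda\ne0$, the solution of \eqref{e:KPZ} on $\T$ is the Cole--Hopf solution $h=\beta^{-1}\log w$, where $\partial_tw=\nu\partial_x^2w+\beta\varsigma w\xi$. It is well defined because $w$ stays positive \cite{Mue91}. When $\lambda=0$, the equation is linear. Our main result is the following.

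\begin{theorem}\label{t:Main}
Let Assumption~\ref{a:Stable} hold. There are constants $c_1,c_2$, depending only on $D,f,\sigma$ and $\gamma$, with the following property.

Let $u_0:\T\to\CB$ belong to $\CC^\alpha$ for every $\alpha<\frac12$, and suppose that $\Theta\circ u_0$ has a continuous lift $h_0:\T\to\R$. Let $u$ solve \eqref{e:RD} on $\R/\eps^{-2}\Z$ with $u(0,x)=u_0(\eps^2x)$, and fix $T>0$. With probability tending to one as $\eps\to0$, the solution exists and takes values in $\CB$ up to time $T\eps^{-4}$. Lifting $\Theta(u)$ continuously from its initial value $h_0(\eps^2\cdot)$, the process
\[
h^\eps(t,x)=\Theta\bigl(u(\eps^{-4}t,\eps^{-2}x)\bigr)-\bigl(\eps^{-4}+c_1\eps^{-2}+c_2\bigr)t
\]
converges in law in $\CC([0,T]\times\T)$ to the solution of \eqref{e:KPZ} with coefficients \eqref{e:Coeff} and initial condition $h_0$. Moreover, for every $t_0>0$, the distance from $u$ to the orbit tends to $0$ in probability, uniformly over $x$ and over times in $[t_0\eps^{-4},T\eps^{-4}]$.
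\end{theorem}

Only the noise is small in this statement: the nonlinearity $f$ is fixed. The constants $c_1$ and $c_2$ describe the shift of the frequency caused by the noise, and no logarithmic correction is needed. If $D$ is a positive multiple of the identity, Assumption~\ref{a:Stable} holds for every hyperbolic attracting cycle. The theorem concerns homogeneous oscillations on a circle; we do not treat travelling wave trains or the infinite line.

The most studied example is the complex Ginzburg--Landau equation.

\begin{corollary}\label{c:CGL}
Let $\alpha_1,\alpha_2\in\R$ satisfy $1+\alpha_1\alpha_2>0$, and let $u$ solve
\[
\partial_tu=(1+i\alpha_1)\partial_x^2u+u-(1+i\alpha_2)|u|^2u+\eps(\xi_1+i\xi_2)\;,\qquad u(0,x)=e^{ih_0(\eps^2x)}\;,
\]
on $\R/\eps^{-2}\Z$, with $h_0\in\CC^\alpha(\T)$ for all $\alpha<\frac12$. Then, for suitable $c_1,c_2$, the process
\[
\arg u(\eps^{-4}t,\eps^{-2}x)+(\alpha_2\eps^{-4}-c_1\eps^{-2}-c_2)t
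\]
converges in law to the solution of \eqref{e:KPZ} with $\nu=1+\alpha_1\alpha_2$, $\lambda=\alpha_2-\alpha_1$ and $\varsigma^2=1+\alpha_2^2$.
\end{corollary}

\begin{proof}
Multiply $u$ by $e^{i(1+\alpha_2)t}$, which preserves the law of the noise. The new equation has the orbit $\gamma(t)=e^{it}$, with $\Theta(z)=\arg z-\alpha_2\log|z|$. Hence $\psi$ maps $\gamma z$ to $\operatorname{Im}z-\alpha_2\operatorname{Re}z$, and \eqref{e:Coeff} gives the stated values. In the frame rotating with $\gamma$, the matrix in \eqref{e:Floquet} is constant, with trace $-2-2k^2$ and determinant $(1+\alpha_1^2)k^4+2(1+\alpha_1\alpha_2)k^2$. So Assumption~\ref{a:Stable} holds. The initial condition lies on the orbit, and Section~\ref{sec:Conv} then shows that $|u|\to1$ uniformly from time $0$ on.
\end{proof}

The proof has the following main features.

\begin{itemize}
\item To handle non-standard discretisations of $(\partial_xh)^2$, Cannizzaro and Matetski \cite{CM18} work with \emph{twisted products}, in which the factors are evaluated at different points and averaged against a measure. Such products arise here as well, since the transversal modes respond to the phase over a non-zero distance. We allow any number of factors and let the measure depend on the phase. This class is closed under all the operations we need, including It\^o's formula.

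\item A second idea of \cite{CM18} is to regard a Green's function as a test function whose scale is set by time, and to test it against an expansion around a base point. This requires only decay estimates, so it applies to kernels other than the heat kernel. For us the linear operator depends on the unknown phase, which varies by order one across the system. Freezing the phase at the base point lets us use the Green's function of \eqref{e:Floquet} all the same (Propositions~\ref{p:Local} and~\ref{p:Kernel}).

\item The system has in general no known invariant measure and no exact Cole--Hopf transform. On the time scale $\eps^{-4}$, all terms up to order four in the fluctuations matter. We remove the terms of order two and three by correcting the Cole--Hopf transform, and we average those of order four. The cubic terms contain a resonance that cannot be removed by a local corrector. Reflection symmetry forces it to have the form $(\partial_x^2h)^3$, which decays just fast enough under the linear flow. Unlike \cite{CM18}, we do not use regularity structures.
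\end{itemize}

We close with related work and the origin of the other tools. Without noise, the phase equation was justified in \cite{MS04} for the Ginzburg--Landau equation and in \cite{DSSS09} for general systems. Nonlinear stability was proved in \cite{SSSU12,dR24}, where the Cole--Hopf transform also appears. Our definition of the phase uses a mode filter, as in \cite{DSSS09}. With noise, phase reduction is known for finite-dimensional systems \cite{GPS18} and for SPDEs near a finite-dimensional attracting manifold \cite{AM22}. These results use a spectral gap, which is absent in our limit.

The KPZ equation has been derived from many models of interfaces and particles, see for instance \cite{BG97,DT16,HQ18,CM18,GHM22,Yan24,HMW25}. In those models the height, or its gradient, is the microscopic variable itself. Our final step follows the martingale method of \cite{BG97}, and approximate Cole--Hopf transforms were used in \cite{DT16,Yan24}. The correctors are in the tradition of perturbed test functions \cite{PSV77} and of normal forms for PDEs \cite{Sha85}.

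\begin{plan*}
Section~\ref{sec:Elements} collects what we need from Floquet theory and introduces twisted products. In Section~\ref{sec:Analysis} we define the phase used in the proof and state the main estimates. Section~\ref{sec:Normal} contains the kernel estimate and the normal form, and Section~\ref{sec:Stoch} the stochastic estimates. Theorem~\ref{t:Main} is proved in Section~\ref{sec:Conv}. The appendix contains the bounds on the Green's function.
\end{plan*}

\subsection*{Spaces and conventions}

Throughout the paper
\[
L=\eps^{-2}\;,\qquad \T_L=\R/L\Z\;,\qquad \kappa=\tfrac1{100}\;,\qquad\delta=\eps^{1-\kappa}\;,\qquad S=\eps^{-1/4}\;.
\]
We write $\jb y=1+|y|$, $\hat g(k)=\int e^{ik\cdot y}g(y)\,\dd y$ and $\phi=\dot\gamma$. Dots denote derivatives in the phase variable $\vt\in\bS$, and primes denote derivatives in space. The norm of $L^q(\Omega)$ is $\|\cdot\|_q$, and bounds involving $q$ or $M$ are asserted for all finite values of these exponents. Implicit constants are uniform in $\eps$, $t$ and $x$. They may depend on $q$, $M$, $T$, $u_0$ and the parameter $R$ introduced below. ``With high probability'' means with probability tending to one.

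We write $\xi=\partial_tW$ and denote the filtration by $(\CF_t)$. Functions on $\T_L$, and $W$ itself, are extended periodically to $\R$. A stochastic integral of $g$ over $\R$ is thus the integral of $g^{\rm per}=\sum_ig(\cdot+iL)$ over $\T_L$. The covariation of two such integrals has density $\sum_i\int_\R g_1(z)\cdot g_2(z+iL)\,\dd z$, and we call the terms with $i\neq0$ \emph{wrap-around terms}. If $g_1,g_2$ decay rapidly away from points $y_1,y_2$, on a scale at most $\sqrt S$, these terms carry a factor $O(\eps^M\jb{y_1-y_2}^M)$.

\section{Elements of Floquet theory and twisted products}\label{sec:Elements}

\subsection{The linearised equation}

Let $\hat U(\vt,s,k)$ be the fundamental matrix of \eqref{e:Floquet} from time $\vt$ to time $\vt+s$. We write $U(\vt,s)$ for the corresponding convolution operator and $U(\vt,s,y)$ for its kernel. Note that $U(\vt,s)\phi(\vt)=\phi(\vt+s)$.

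For small $k$, the simple multiplier $1$ persists as $e^{\omega\Lambda(k)}$. There are a periodic column vector $\phi_k$ and a periodic row vector $\psi_k$, with $\phi_0=\phi$, $\psi_0=\psi$ and $\psi_k\phi_k=1$, such that
\[
\hat U(\vt,s,k)\phi_k(\vt)=e^{s\Lambda(k)}\phi_k(\vt+s)\;,\qquad\dot\psi_k+\psi_k(J-k^2D)=\Lambda(k)\psi_k\;.
\]
All these objects are real and smooth in $k^2$. Write $\psi_k=\psi+k^2\tilde\psi+O(k^4)$. Expanding the second identity, multiplying by $\phi$ and averaging, we find
\begin{equation}\label{e:Psi2}
\Lambda(k)=-\nu k^2+O(k^4)\;,\qquad \dot{\tilde\psi}+\tilde\psi J=\psi D-\nu\psi\;.
\end{equation}

Fix a smooth even cutoff $\chi$, equal to $1$ near $0$. We take its support so small that, on it, these objects are defined, $\Lambda(k)\le-\nu k^2/2$, and the other multipliers stay away from the unit circle. Outside this support we extend $\Lambda$ to an even function in $\CC_c^\infty$, and we also write $\Lambda$ for the associated Fourier multiplier. Let $p_s$ be the function with $\hat p_s=\chi e^{s\Lambda}$. The next lemma is proved in the appendix.

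\begin{lemma}\label{l:Green}
The following hold uniformly in $\vt$.
\begin{enumerate}
\item For all $s>0$, $|U(\vt,s,y)|\lesssim s^{-1/2}\jb{y/\sqrt s}^{-M}$. For $s\le1$, the same bound holds for all $\vt$-derivatives. For $s>0$, the kernel is a smooth function of $(\vt,s)$ with values in Schwartz space.
\item For $s\ge0$, $|\partial_y^mp_s(y)|\lesssim\jb s^{-(1+m)/2}\jb{y/\jb s^{1/2}}^{-M}$. For $s\ge1$,
\[
|U(\vt,s,y)-\phi(\vt+s)\psi(\vt)p_s(y)|\lesssim s^{-1}\jb{y/\sqrt s}^{-M}\;.
\]
\item Every derivative of $\hat U$ in $(\vt,k)$ is bounded by a polynomial in $(s,k)$. For $k$ bounded away from $0$, this bound gains a factor $e^{-cs}$. The same gain holds for $\hat U(\vt,s,k)(1-\phi_k(\vt)\psi_k(\vt))$ on the support of $\chi$.
\end{enumerate}
\end{lemma}

Let $\ell(\vt,\cdot)$ be the even, row-valued Schwartz function with $\hat\ell(\vt,k)=\chi(k)\psi_k(\vt)$. For $V:\R\to\R^n$ we set
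\[
\ell_\vt(V)=\int\ell(\vt,y)V(y)\,\dd y\;,\qquad \Pi_\vt V=V-\phi(\vt)\ell_\vt(V)\;.
\]
On constant functions $\ell_\vt$ acts as $\psi(\vt)$. Hence $\Pi_\vt$ is a projection which annihilates the constant $\phi(\vt)$. The equation for $\psi_k$ gives
\begin{equation}\label{e:Ell}
\dot\ell(V)+\ell(DV''+JV)=\ell(\Lambda V)\;.
\end{equation}

\subsection{Twisted products}

\begin{definition}
A \emph{twisted product of degree $j\ge0$} is a map
\[
F(\vt,V)=\int_{\R^j}\mu(\vt,\dd y)\bigl[V(y_1),\dots,V(y_j)\bigr]\;,
\]
defined for $\vt\in\bS$ and continuous $V:\R\to\R^n$ of polynomial growth. Here $\mu(\vt,\cdot)$ is a symmetric measure with values in the real $j$-linear forms on $\R^n$. It is required to be smooth in $\vt$ for each of the norms $\int\jb y^M|\mu|(\dd y)$.

We call $F$ \emph{smooth} if $\mu$ has a density which is a smooth function of $\vt$ with values in Schwartz space. We call it \emph{even} or \emph{odd} if $F(\vt,V(-\cdot))=\pm F(\vt,V)$, and \emph{invariant} if $F(\vt,V+c\phi(\vt))=F(\vt,V)$ for all $c\in\R$.
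\end{definition}

The measures $|\mu(\vt,\cdot)|$ are all dominated by a multiple of $\int_\bS(|\mu|+|\dot\mu|)\,\dd\vt$, which has moments of every order. The \emph{symbol} of $F$ is $\hat F(\vt,k)=\int e^{ik\cdot y}\mu(\vt,\dd y)$. Invariance means that $\hat F(\vt,k)[\phi(\vt),\dots]=0$ when $k_1=0$.

Let $\nabla$ denote the derivative in $V$. For smooth $F$ we define
\[
\partial_0F=\nabla F[V']\;,\qquad\CL F=\dot F+\nabla F[DV''+JV]\;.
\]
Thus $\partial_0$ multiplies the symbol by $i(k_1+\dots+k_j)$. For any $F$ and $s>0$, the product
\[
\CU_sF(\vt,V)=F\bigl(\vt+s,U(\vt,s)V\bigr)
\]
is smooth, and $\CL\,\CU_sF=\partial_s\CU_sF$. The operator $\CU_s$ preserves invariance and parity.

\begin{definition}
A \emph{corrector} is a product of the form $G=G_0+\int_0^1\CU_sF\,\dd s$, where $G_0$ and $F$ are even, invariant and of the same degree, and $G_0$ is smooth. We set $\CL G=\CL G_0+\CU_1F-F$.
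\end{definition}

The obstruction to solving $\CL G=F$ is the \emph{resonant symbol}
\[
q_F(k)=\overline{\hat F(\cdot,k)[\phi_{k_1},\dots,\phi_{k_j}]}\;,
\]
where the bar is the mean over $\bS$. It is defined, smooth and symmetric near $k=0$. If $F$ is even, then $q_F$ is real and even. If $F$ is invariant, then $q_F$ vanishes on the hyperplanes $\{k_i=0\}$.

Conversely, let $q\in\CC_c^\infty(\R^j)$ be symmetric, vanish on these hyperplanes, and be either real and even or imaginary and odd. We denote by $\BF[q]$ the product with symbol $q(k)\bigotimes_i\hat\ell(\vt,k_i)$. It is smooth and invariant, it has the parity of $q$, and its resonant symbol equals $q$ near $0$.

\section{Analysis of the phase equation}\label{sec:Analysis}

In this section we introduce the objects used in the proof and state the three estimates on which it rests.

\subsection{Preliminary reductions}

We modify $f$ and $\sigma$ outside a large ball so that they are bounded together with all their derivatives. The ball is chosen to contain a neighbourhood of all ODE trajectories issued from the range of $u_0$, and of the orbit. We will see that with high probability $u$ does not leave it, so the modification is harmless. The solution is now global.

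Suppose that $\|u(0)\|_{\CC^{1/4}}$ is bounded by a power of $\eps^{-1}$. The mild formulation, the Burkholder--Davis--Gundy (BDG) inequality and Kolmogorov's criterion give a constant $C$ such that, with high probability,
\begin{equation}\label{e:Crude}
|u(t,x)-u(\bar t,\bar x)|\le\eps^{-C}\bigl(|t-\bar t|^{1/8}+|x-\bar x|^{1/4}\bigr)\qquad\text{for }t,\bar t\le T\eps^{-4}\;.
\end{equation}
We use this to replace suprema by maxima over grids with polynomially many points.

A family of initial conditions is \emph{well prepared} if its $\CC^{1/4}$ norms are bounded by a fixed power of $\eps^{-1}$ and
\begin{equation}\label{e:Prepared}
\sup_x\bigl|u(0,x)-\gamma(h_0(\eps^2x))\bigr|\le\eps^{1-\kappa/2}\;.
\end{equation}

\begin{lemma}\label{l:Layer}
In the setting of Theorem~\ref{t:Main}, let $z(\cdot,x)$ solve the ODE with $z(0,x)=u_0(\eps^2x)$, and put $t_1=\omega\lceil\log^2\eps\rceil$. With high probability, $|u-z|\le\frac12\eps^{1-\kappa/2}$ on $[0,t_1]\times\T_L$.
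\end{lemma}

The proof is given in Section~\ref{sec:Layer}. By this lemma and \eqref{e:Crude}, $u(t_1)$ is well prepared with high probability. Also, $h^\eps-h_0\to0$ uniformly on $[0,\eps^4t_1]$. By the Markov property, it suffices to prove the theorem for every deterministic well-prepared family. Except in Section~\ref{sec:Layer}, we assume from now on that we are in this situation.

\subsection{The filtered phase and its expansions}

For $v\in\CC(\T_L,\R^n)$, put
\[
[v]=\sup_x\operatorname{dist}\bigl(v(x),\gamma(\bS)\bigr)+\sup_{x,y}\jb y^{-1/2}|v(x+y)-v(x)|\;.
\]
Since $h_0\in\CC^{1/2-\kappa/4}$, we have $[u(0)]\lesssim\eps^{1-\kappa/2}$.

Suppose that $[u(t)]$ is small, and let $\gamma(\vt_*)$ be the point of the orbit closest to $u(t,x)$. The function $\vt\mapsto\ell_\vt(u(t,x+\cdot)-\gamma(\vt))$ is $O([u(t)])$ at $\vt_*$, and its derivative is $-1+O([u(t)]+|\vt-\vt_*|)$. It therefore has a unique zero $\theta(t,x)$ near $\vt_*$. We lift $\theta$ continuously to $\R$, with $\theta(0,x)=h_0(\eps^2x)+O(\delta)$. The local description of $u$ at the base point $(t,x)$ is
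\begin{equation}\label{e:V}
V_{t,x}(y)=u(t,x+y)-\gamma(\theta(t,x))\;,\qquad\ell_{\theta(t,x)}(V_{t,x})=0\;,\qquad|V_{t,x}(y)|\lesssim[u(t)]\jb y^{1/2}\;.
\end{equation}

Let $c_1$ be a constant, to be chosen in Section~\ref{sec:Proof}, and fix $R>\|h_0\|_\infty+1$. Define
\[
\eta=\theta-(1+c_1\eps^2)t\;,\qquad E=e^{\beta\eta}\;,\qquad \CH(r)=\int_0^re^{\beta s}\,\dd s\;,
\]
and the stopping time
\[
\tau=T\eps^{-4}\wedge\inf\bigl\{t:[u(t)]\ge\delta\ \text{ or }\ \|\eta(t)\|_\infty\ge R\bigr\}\;.
\]
All identities and pointwise bounds for fields built from $\theta$ and $V$ are understood on $\{t\le\tau\}$. Moments of such fields always include the indicator of this event. We usually omit the base point.

The constraint in \eqref{e:V} is a smooth function of $(\vt,u)\in\bS\times H^{-2}(\T_L)$, and $u$ is a semimartingale in $H^{-2}$. We may therefore differentiate it and apply It\^o's formula. Put $\rho=(1-\dot\ell(V))^{-1}$ and $\zeta=\ddot\ell(V)-\dot\psi\phi$, with all coefficients evaluated at $\theta$. Then
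\begin{equation}\label{e:ThetaX}
\theta'=\rho\,\ell(V')\;,\qquad\theta''=\rho\bigl(\ell(V'')+2\dot\ell(V')\theta'+\zeta(\theta')^2\bigr)\;,\qquad\rho'=\rho^2\bigl(\dot\ell(V')+\zeta\theta'\bigr)\;.
\end{equation}
We abbreviate $m\,\dd W=\int_{\T_L}m(x,z)\,W(\dd t,\dd z)$. Using \eqref{e:Ell}, we get $\dd\theta=b\,\dd t+\eps\,m\,\dd W$, where
\begin{equation}\label{e:ThetaT}
\begin{aligned}
m(x,z)&=\rho\,\ell^{\rm per}(\theta,z-x)\,\sigma(u(z))\;,\\
b&=1+\rho\Bigl(\ell(\Lambda V)+\ell(N)+\eps^2\dot\ell(\mathsf n)+\tfrac12\eps^2\zeta\,C(x,x)\Bigr)\;.
\end{aligned}
\end{equation}
Here
\[
N=f(\gamma+V)-f(\gamma)-JV\;,\quad\mathsf n(y)=\sigma(u(x+y))\,m(x,x+y)^{\mathsf T}\;,\quad C(x,\bar x)=\int_{\T_L}m(x,z)\cdot m(\bar x,z)\,\dd z\;.
\]
In particular $|b-1|+|\theta'|\lesssim\delta$ and $|C|\lesssim1$.

We say that a kernel $\tilde m(x,z)$ has \emph{size} $r$ if $|\tilde m(x,z)|\le g(z-x)$ for a deterministic $g$ with $\|g\|_{L^1(\T_L)}\lesssim r$. Its operator norm on $L^2$ is then $O(r)$. The kernel $m$ has size $1$.

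\begin{definition}\label{d:P}
For $j\ge0$, a field $A(t,x)$ belongs to $\CP_j$ if
\[
A(t,x)=\sum_{\substack{a,i\ge0\\ j\le2a+i\le4}}\eps^{2a}F^{a,i}\bigl(\theta(t,x),V_{t,x}\bigr)+O(\delta^5)\;,
\]
where $F^{a,i}$ is a twisted product of degree $i$ that does not depend on $\eps$. We call $2a+i$ the \emph{order} of the term. We write $\CP_j^+$ if all the $F^{a,i}$ are even, and $\CP_j^-$ if they are all odd. A family of fields indexed by $y\in\R^m$ is \emph{tempered in $\CP_j$} if the norms of its coefficients and the constant in its remainder grow at most polynomially in $y$.
\end{definition}

By \eqref{e:V}, replacing $F(\vt,V)$ by $F(\vt,\Pi_\vt V)$ does not change the field. We can thus always take the coefficients to be invariant, without changing their parity. Elements of $\CP_j$ are $O(\delta^j)$ for $j\le5$, and $\CP_i\CP_j\subset\CP_{i+j}$ with the usual rule for parities. Integrating a tempered family against a Schwartz function gives an element of $\CP_j$. Finally, Taylor's formula applied to \eqref{e:ThetaX} and \eqref{e:ThetaT} shows that
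\begin{equation}\label{e:Classes}
\rho,\ C(x,x)\in\CP_0^+\;,\qquad\theta',\ \rho'\in\CP_1^-\;,\qquad\theta'',\ b-1\in\CP_1^+\;.
\end{equation}
Wrap-around terms are absorbed in the remainders.

\subsection{The main estimates}

The first estimate says that $V$ is locally Gaussian. It removes the loss $\eps^{-\kappa}$ allowed by the stopping time. Let $\CK(\vt,s;y,z)$ be the kernel of $\Pi_{\vt+s}U(\vt,s)$. Given $(t,x)$, put $t_0=(t-S)\vee0$. On $\{t_0\le\tau\}$, put $\vt=\theta(t_0,x)$ and
\begin{equation}\label{e:X}
X_{t,x}(y)=\int_0^{t-t_0}\!\!\int_\R\CK(\vt+r,t-t_0-r;y,z)\,\sigma(\gamma(\vt+r))\,W(t_0+\dd r,x+\dd z)\;.
\end{equation}
Off this event, put $X_{t,x}=0$.

\begin{proposition}\label{p:Local}
We have $\|X_{t,x}(y)\|_q\lesssim\jb y^{1/2}$, and
\begin{align}
\bigl\|\one_{t\le\tau}\bigl(V_{t,x}(y)-\eps X_{t,x}(y)\bigr)\bigr\|_q&\lesssim\eps^{21/20}\jb y&&\text{for }t\ge S,\ y\in\R\;,\label{e:Local1}\\
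\|V_{t,x}(y)\|_q&\lesssim\eps^{1-\kappa/2}\jb y^{1/2}&&\text{for }t\ge0,\ |y|\le\eps^{-1/10}\;.\label{e:Local2}
\end{align}
In particular, for $t\ge S$ we have $\|V_{t,x}(y)\|_q\lesssim\eps\jb y$, and $\|A(t,x)\|_q\lesssim\eps^j$ for all $A\in\CP_j$ with $j\le4$.
\end{proposition}

The second estimate is a law of large numbers.

\begin{proposition}\label{p:Average}
Let $A\in\CP_j$ with $j\le4$. There is a constant $\av(A)$, determined by the coefficients of order $j$, such that
\[
\lim_{\eps\to0}\ \sup_{t,x}\ \E\Bigl|\eps^4\int_0^{t\wedge\tau}\bigl(\eps^{-j}A(r,x)-\av(A)\bigr)\,\dd r\Bigr|=0\;.
\]
\end{proposition}

The third is the corrected Cole--Hopf transform.

\begin{proposition}\label{p:Normal}
There are a choice of $c_1$, depending only on the model, and a field $Z=\CH(\eta)+O(\delta^2)$ such that, in the sense of distributions in $x$,
\begin{equation}\label{e:Z}
\dd Z=\bigl(\nu\partial_x^2Z+\partial_x^2A_1+\partial_xA_3+EY\bigr)\dd t+\eps E\,(m+\tilde m)\,\dd W\;.
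\end{equation}
Here $A_1=O(\delta)$, $A_3=O(\delta^3)$, the kernel $\tilde m$ has size $\delta$, and
\[
Y=Y_\star+\int_0^LY_s\,\dd s\;.
\]
The fields $Y_\star$ and $Y_s$ belong to $\CP_4$. Their coefficients depend only on the model and, continuously, on $s$. Uniformly in $s$,
\begin{equation}\label{e:Ys}
|Y_s|\lesssim\delta^4\jb s^{-3/2}\;,\qquad\text{and}\qquad\|Y_s(t,x)\|_q\lesssim\eps^4\jb s^{-3/2}\quad\text{for }t\ge S\;.
\end{equation}
\end{proposition}

On the macroscopic scale each derivative $\partial_x$ is worth a factor $\eps^2$. The terms with $A_1$ and $A_3$ are then $o(\eps^4)$, and only $EY$ survives. Propositions~\ref{p:Local} and~\ref{p:Average} hold for any value of $c_1$, and their proofs do not use Proposition~\ref{p:Normal}.

\section{Kernel estimates and normal forms}\label{sec:Normal}

\subsection{The Green's function as a test function}

At time $s$, the kernel $U$ is a test function at scale $\sqrt s$. Paired with $V$, which grows like $\jb y^{1/2}$, it gives a quantity of order $s^{1/4}$. The projection $\Pi$ gains a factor $s^{-1/2}$ and turns this growth into decay.

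\begin{proposition}\label{p:Kernel}
Uniformly in $\vt$, $s>0$ and $y\in\R$,
\[
\int|\CK(\vt,s;y,z)|\jb z^{1/2}\,\dd z\lesssim\jb y^{1/2}\wedge\jb ys^{-1/4}\;,\qquad\|\CK(\vt,s;y,\cdot)\|_{L^2}\lesssim s^{-1/4}\wedge\jb ys^{-3/4}\;.
\]
For $s\le S$, the second bound also holds for the periodised kernel.
\end{proposition}

\begin{proof}
By definition,
\[
\CK(\vt,s;y,z)=U(\vt,s,y-z)-\phi(\vt+s)\int\ell(\vt+s,\bar y)\,U(\vt,s,\bar y-z)\,\dd\bar y\;.
\]
For $s\le\jb y^2$, the first entry of each minimum is the smaller one, and the bounds follow from Lemma~\ref{l:Green}(1).

Let $s\ge\jb y^2$. By Lemma~\ref{l:Green}(2), for every $\bar y$,
\[
|U(\vt,s,\bar y-z)-\phi(\vt+s)\psi(\vt)p_s(z)|\lesssim s^{-1}\jb{\bar y}\,\jb{\bar y/\sqrt s}^M\jb{z/\sqrt s}^{-M}\;.
\]
The subtracted term does not depend on $\bar y$ and is annihilated by $\Pi_{\vt+s}$. Hence $|\CK(\vt,s;y,z)|\lesssim\jb ys^{-1}\jb{z/\sqrt s}^{-M}$, which gives both bounds. All the majorants used are superpositions of bumps of width $\sqrt s$. For $s\le S$, periodisation changes their $L^2$ norms by a bounded factor.
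\end{proof}

\subsection{Calculus of twisted products}

We begin with changes of the base point. Put $\tilde C=(\partial_x+\partial_{\bar x})C(x,\bar x)$.

\begin{lemma}\label{l:Shift}
\begin{enumerate}
\item The family $\theta(x+y)-\theta(x)$ is tempered in $\CP_1$, with linear term $\ell(V(y+\cdot))$. If $A\in\CP_j$, then $A(t,x+y)$ is tempered in $\CP_j$.
\item The families $C(x+y_1,x+y_2)$ and $\tilde C(x+y_1,x+y_2)$ are tempered in $\CP_0$ and $\CP_1$ respectively. Uniformly in both arguments, $|\tilde C|\lesssim\delta$, and $\|\tilde C\|_q\lesssim\eps$ for $t\ge S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=\theta(x+y)-\theta(x)$, so that $|\Delta|\lesssim\delta|y|$. We have
\begin{equation}\label{e:Rebase}
V_{t,x+y}=V(y+\cdot)+\gamma(\theta)-\gamma(\theta+\Delta)\;.
\end{equation}
Apply $\ell_{\theta+\Delta}$, which annihilates the left-hand side, and expand in $\Delta$. For certain smooth functions $g_i$ this gives
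\[
\Delta=\sum_{i=0}^3\frac{\Delta^i}{i!}(\partial_\vt^i\ell)(V(y+\cdot))+\sum_{i=2}^4g_i(\theta)\Delta^i+O(\delta^5\jb y^5)\;.
\]
Repeated substitution of this identity into itself gives the expansion of $\Delta$. Inserting it, together with \eqref{e:Rebase}, into $F(\theta+\Delta,V_{t,x+y})$ proves the rest of (1).

For (2), put $a=\sigma\sigma^{\mathsf T}$. Then $C(x,\bar x)=\sum_iC^0(x,\bar x+iL)$, where
\[
C^0(x,\bar x)=\rho(x)\rho(\bar x)\int_\R\ell(\theta(x),z-x)\,a(u(z))\,\ell(\theta(\bar x),z-\bar x)^{\mathsf T}\,\dd z\;.
\]
When $\partial_x+\partial_{\bar x}$ falls on $\rho$ or $\theta$, it produces a factor in $\CP_1$. When it falls on the arguments $z-x$ and $z-\bar x$, it produces the $z$-derivative of $\ell\otimes\ell$, which has integral zero. In that term we may replace $a(u(z))$ by $a(u(z))-a(\gamma(\theta(x)))=O(|V(z-x)|)$. Every term decays rapidly in $x-\bar x$. The bounds now follow from \eqref{e:V} and Proposition~\ref{p:Local}, and the expansions from (1) and Taylor's formula.
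\end{proof}

From now on, a twisted product also denotes the field obtained by evaluating it at $(\theta,V)$.

\begin{lemma}\label{l:Ito}
\begin{enumerate}
\item Let $H$ be smooth and invariant, of degree $j$. If $H$ is odd, then $\partial_x(EH)\in E(\partial_0H+\CP^+_{j+1})$. If $H$ is even, then $\partial_x^2(EH)\in E(\partial_0^2H+\CP^+_{j+1})$.
\item Let $G$ be a corrector of degree $j$. Then
\[
\dd(EG)=E\bigl(\CL G+\eps^2G^\circ+A\bigr)\dd t+\eps E\,m_G\,\dd W\;.
\]
Here $A\in\CP_{j+1}^+$, the kernel $m_G$ has size $\delta^{(j-1)\vee0}$, and $G^\circ$ is an even twisted product of degree $j-2$, equal to zero if $j\le1$. The product $G^\circ$ does not depend on $c_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any smooth product $F$, the chain rule gives
\begin{equation}\label{e:Chain}
\partial_xF=\partial_0F+\theta'\bigl(\dot F-\nabla F[\phi]\bigr)\;,
\end{equation}
and $\nabla F[\phi]=0$ if $F$ is invariant. Both $H$ and $\partial_0H$ are invariant. Hence the only term in $\partial_x^2H$ in which the degree drops is $-(\theta')^2\nabla\dot H[\phi]$, and it has order $j+1$. Together with $E'=\beta\theta'E$ and \eqref{e:Classes}, this proves (1).

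For (2), suppose first that $G$ is smooth. Apply It\^o's formula to $G(\theta,u(x+\cdot)-\gamma(\theta))$ and use $\nabla G[f(\gamma)]=\nabla G[\phi]=0$. This gives
\begin{align*}
\dd G={}&\Bigl(\CL G+(b-1)\dot G+\nabla G[N]+\eps^2\nabla\dot G[\mathsf n]+\tfrac12\eps^2C(x,x)\bigl(\ddot G-\nabla\dot G[\phi]\bigr)+\tfrac12\eps^2\operatorname{tr}(a\nabla^2G)\Bigr)\dd t\\
&+\eps\bigl(\dot G\,m\,\dd W+\nabla G[\sigma(u)\,\dd W]\bigr)\;.
\end{align*}
Up to wrap-around terms, the trace is obtained by setting two variables of the kernel equal to $z$, contracting with $a(\gamma+V(z))$ and integrating over $z$. Replacing $a(\gamma+V(z))$ by $a(\gamma)$ defines $2G^\circ$. The error made, and all the remaining drift terms other than $\CL G$, belong to $\CP_{j+1}^+$.

Next, $\dd E=E(b_E\,\dd t+\eps\beta m\,\dd W)$, where
\[
b_E=\beta(b-1-c_1\eps^2)+\tfrac12\beta^2\eps^2C(x,x)\in\CP_1^+\;.
\]
The product rule adds the drift $b_EG+\beta\eps^2(C(x,x)\dot G+\nabla G[\mathsf n])$, which also belongs to $\CP_{j+1}^+$. The size of $m_G$ is read off from \eqref{e:V}.

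It remains to treat $G=\int_0^1\CU_sF\,\dd s$. Apply the above to $\int_{s_0}^1\CU_sF\,\dd s$, whose image under $\CL$ is $\CU_1F-\CU_{s_0}F$, and let $s_0\to0$. Since $V$ is continuous, $\CU_{s_0}F\to F$ boundedly. By Lemma~\ref{l:Green}(1), the kernel of $\CU_sF$ and its $\vt$-derivatives have majorants, independent of $\vt$, with the following properties. Their moments are bounded uniformly in $s\le1$. Their weighted one-variable marginals have $L^2$ norm $O(s^{-1/4})$. Their restrictions to a diagonal have moments $O(s^{-1/2})$. These bounds are integrable at $s=0$, so all the other terms converge, together with their expansions.
\end{proof}

\subsection{The homological equation}

Put $\Lambda_j(k)=\Lambda(k_1)+\dots+\Lambda(k_j)$.

\begin{lemma}\label{l:Solve}
Let $F$ be smooth, even and invariant, of degree $j\ge1$. Suppose that $q_F=\Lambda_jg$ near $0$, where $g$ is smooth and vanishes on the coordinate hyperplanes. Then $F=\CL G$ for a smooth, even and invariant $G$.
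\end{lemma}

\begin{proof}
For each $k$, the equation $\CL G=F$ is a linear ODE in $\vt$ for the symbol. Write $\hat U^\otimes=\bigotimes_i\hat U(\vt,s,k_i)$. For $k\ne0$, at least one factor decays exponentially in $s$. The unique periodic solution is then
\[
\hat G(\vt,k)=-\int_0^\infty\hat F(\vt+s,k)\,\hat U^\otimes\,\dd s\;.
\]
By Lemma~\ref{l:Green}(3), it is smooth for $k\ne0$ and decays rapidly at infinity, with all its derivatives. The formula also shows that it inherits symmetry, parity and reality from $\hat F$. It inherits invariance because $\hat U(\vt,s,0)\phi(\vt)=\phi(\vt+s)$.

For $k$ near $0$, let $P=\bigotimes_i\phi_{k_i}(\vt)\psi_{k_i}(\vt)$. The integral defining $\hat G(1-P)$ converges exponentially, uniformly near $k=0$, and is smooth there. The part $\hat GP$ is determined by the scalar $\mathsf g=\hat G[\phi_{k_1},\dots,\phi_{k_j}]$. This scalar solves $(\partial_\vt+\Lambda_j)\mathsf g=\mathsf f$, where $\mathsf f=\hat F[\phi_{k_1},\dots,\phi_{k_j}]$ has mean $q_F$. Therefore
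\[
\mathsf g=g+(\partial_\vt+\Lambda_j)^{-1}(\mathsf f-q_F)\;.
\]
On functions of mean zero, the inverse depends smoothly on $\Lambda_j$ near $0$. So $\hat G$ extends smoothly to $k=0$. For $j\ge2$, invariance at $k=0$ follows by continuity. For $j=1$, it is the identity $\mathsf g(\vt,0)=0$, which holds because $g$ and $\mathsf f$ vanish at $k=0$.
\end{proof}

\begin{lemma}\label{l:Reduce}
Let $F$ be an even invariant twisted product of degree $j$. There are a corrector $G$ and a smooth invariant product $H$, both of degree $j$, as follows.
\begin{enumerate}
\item If $j=0$, then $F=\overline F+\CL G$.
\item If $j=1$, then $F=\CL G+\partial_0H$ with $H$ odd.
\item If $j=2$ and the function $\vt\mapsto F(\vt,\,y\mapsto y\phi(\vt))$ has mean zero, then $F=\CL G+\partial_0^2H$ with $H$ even.
\item If $j=3$, then $F=\CL G+\partial_0H+\BF[k_1^2k_2^2k_3^2\,r_\star]$ with $H$ odd. The function $r_\star$ is smooth, real, even and symmetric, and it is supported where $\chi(k_1)=\chi(k_2)=\chi(k_3)=1$.
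\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear, since $\CL=\partial_\vt$ in degree zero. Let $j\ge1$. By invariance, $q_F=k_1\cdots k_j\,r$, where $r$ is smooth, real and symmetric, with $r(-k)=(-1)^jr(k)$. For $j=2$, since $\partial_k\phi_k=0$ at $k=0$, the number $-r(0)=-\partial_{k_1}\partial_{k_2}q_F(0)$ is the mean appearing in (3).

We have $F=\CU_1F-\CL\int_0^1\CU_sF\,\dd s$ and $q_{\CU_1F}=e^{\Lambda_j}q_F$. We may therefore assume that $F$ is smooth. Below, functions defined near $0$ are multiplied by a symmetric even cutoff before we apply $\BF$.

For $j=1$, take $H=\BF[-ir]$. Then $F-\partial_0H$ has vanishing resonant symbol near $0$, and Lemma~\ref{l:Solve} applies.

For $j=2$, use the variables $k_\pm=k_1\pm k_2$. Both $r$ and $\Lambda_2$ are even in each of them. On the line $k_+=0$, the function $r$ vanishes at the origin, while $\Lambda_2=-\frac\nu2k_-^2+O(k_-^4)$. So their quotient $g(k_-)$ is smooth and even. The function $r-g(k_-)\Lambda_2$ is even in $k_+$ and vanishes for $k_+=0$. It therefore equals $-k_+^2\tilde r$, with $\tilde r$ smooth and even in both variables. Take $H=\BF[k_1k_2\tilde r]$. The resonant symbol of $F-\partial_0^2H$ is $\Lambda_2k_1k_2g$, and Lemma~\ref{l:Solve} applies.

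For $j=3$, restrict $r$ to the plane $k_1+k_2+k_3=0$. Symmetry and oddness give
\[
r(k,-k,0)=r(-k,k,0)=-r(k,-k,0)\;.
\]
So the restriction vanishes on the three lines $\{k_i=0\}$, and it is divisible by $k_1k_2k_3$. Extending the quotient off the plane and dividing the difference by $k_1+k_2+k_3$, we obtain
\[
r=(k_1+k_2+k_3)\,\tilde r+k_1k_2k_3\,r_\star
\]
near $0$, with $\tilde r$ and $r_\star$ smooth. After averaging over permutations and over $k\mapsto-k$, both are symmetric and even. Take $H=\BF[-ik_1k_2k_3\tilde r]$ and apply Lemma~\ref{l:Solve} to $F-\partial_0H-\BF[k_1^2k_2^2k_3^2r_\star]$, whose resonant symbol vanishes near $0$.
\end{proof}

\subsection{The corrected transform: proof of Proposition~\ref{p:Normal}}\label{sec:Proof}

Since $\nu\beta=\lambda$, It\^o's formula gives
\begin{equation}\label{e:Start}
\begin{aligned}
\dd\CH(\eta)&=\bigl(\nu\partial_x^2\CH(\eta)+EA\bigr)\dd t+\eps E\,m\,\dd W\;,\\
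A&=b-1-c_1\eps^2+\tfrac12\beta\eps^2C(x,x)-\nu\theta''-\lambda(\theta')^2\in\CP_1^+\;.
\end{aligned}
\end{equation}
For two fields, write $A\equiv\bar A$ if
\[
E(A-\bar A)\,\dd t=\dd(EG)+\bigl(\partial_x^2A_1+\partial_xA_3\bigr)\dd t+\eps E\,\tilde m\,\dd W\;,
\]
with $G=O(\delta^2)$, $A_1=O(\delta)$, $A_3=O(\delta^3)$ and $\tilde m$ of size $\delta$. It suffices to show that $A\equiv Y$. Indeed, $Z=\CH(\eta)-EG$ then satisfies \eqref{e:Z}, once $\nu EG$ is added to $A_1$.

\medskip\noindent\emph{Order one.}
The term of order one in $A$ is $\ell(\Lambda V)-\nu\ell(V'')=\partial_0^2H_1$, where
\[
\hat H_1(\vt,k)=-k^{-2}\bigl(\Lambda(k)+\nu k^2\bigr)\hat\ell(\vt,k)\;.
\]
By \eqref{e:Psi2}, this symbol is smooth and $O(k^2)$. So $H_1$ is smooth, even and invariant. By Lemma~\ref{l:Ito}(1),
\[
A\equiv A-E^{-1}\partial_x^2(EH_1)\in\CP_2^+\;.
\]

\medskip\noindent\emph{Order two.}
Let $F$ be the coefficient $F^{0,2}$ of this last field. We check the hypothesis of Lemma~\ref{l:Reduce}(3) by evaluating $F$ on $V(y)=y\phi$. This function is odd, so it is fixed by $\Pi$, and it is annihilated by $\dot\ell$ and by $\ell\circ\Lambda$. Also $V'=\phi$ and $V''=0$. There are four contributions.

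First, $H_1$ and its $\vt$-derivatives annihilate affine functions. By \eqref{e:Chain}, the term $E^{-1}\partial_x^2(EH_1)$ contributes nothing. Second, $(\theta')^2$ contributes $\ell(\phi)^2=1$. Third, by \eqref{e:ThetaX}, $\theta''$ contributes $2\dot\psi\phi-\dot\psi\phi=-\psi\ddot\gamma$.

Finally, let $f^{(2)}$ be the second derivative of $f$ at $\gamma$. Since $\int y^2\ell(\vt,y)\,\dd y=-2\tilde\psi$, the drift $b$ contributes $\frac12\ell(f^{(2)}[V,V])=-\tilde\psi f^{(2)}[\phi,\phi]$. Differentiating the ODE twice gives $f^{(2)}[\phi,\phi]=\dddot\gamma-J\ddot\gamma$. Integrating by parts and using \eqref{e:Psi2}, we see that this contribution has mean
\[
\overline{(\dot{\tilde\psi}+\tilde\psi J)\ddot\gamma}=\lambda-\nu\,\overline{\psi\ddot\gamma}\;.
\]
The total mean is thus $\lambda-\nu\overline{\psi\ddot\gamma}+\nu\overline{\psi\ddot\gamma}-\lambda=0$, as required.

Hence $F=\CL G+\partial_0^2H$. By Lemma~\ref{l:Ito}, $F$ is equivalent to an element of $-\eps^2G^\circ+\CP_3^+$. What remains at order two is $\eps^2(g(\theta)-c_1)$, for a smooth function $g$ that does not depend on $c_1$. We choose $c_1=\overline g$. Lemmas~\ref{l:Reduce}(1) and~\ref{l:Ito}(2) then show that $A$ is equivalent to an element of $\CP_3^+$.

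\medskip\noindent\emph{Order three.}
Apply Lemmas~\ref{l:Reduce}(4) and~\ref{l:Ito} to the cubic coefficient. The divergence term $\partial_x(EH)$ is allowed, since $H=O(\delta^3)$. This leaves the resonant term and a term $\eps^2F$ with $F$ even and linear. The latter is removed in the same way by Lemma~\ref{l:Reduce}(2). So $A$ is equivalent to an element of $\BF[k_1^2k_2^2k_3^2r_\star]+\CP_4$.

Let $\mu_\star$ be the Schwartz function on $\R^3$ with $\hat\mu_\star=-r_\star$, and define
\[
B(v_1,v_2,v_3)(x)=\int\mu_\star(y)\prod_{i=1}^3v_i(x+y_i)\,\dd y\;,\qquad w_s=p_s''*\theta\;,\qquad\Gamma_s=B(w_s,w_s,w_s)\;.
\]
By Lemma~\ref{l:Shift}(1) and the support condition on $r_\star$, we have $\Gamma_0\in\BF[k_1^2k_2^2k_3^2r_\star]+\CP_4$. It remains to remove $\Gamma_0$.

\medskip\noindent\emph{The resonant term.}
Put $Q=b-1-\Lambda\theta$. The linear term of $\Lambda\theta$ is $\ell(\Lambda V)$ by Lemma~\ref{l:Shift}(1), so $Q\in\CP_2$. Since $\partial_sp_s=\Lambda p_s$,
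\[
\dd w_s=\bigl(\partial_sw_s+p_s''*Q\bigr)\dd t+\eps\,(p_s''*m)\,\dd W\;.
\]
Let $C_s$ and $\tilde C_s$ be the convolutions of $C$ and $\tilde C$ with $p_s''$ in both variables. It\^o's formula gives
\begin{equation}\label{e:Gamma}
\dd(E\Gamma_s)=E\bigl(\partial_s\Gamma_s+Y_s^{(1)}+I_s\bigr)\dd t+\eps E\,m_s\,\dd W\;,
\end{equation}
where
\begin{align*}
Y_s^{(1)}&=b_E\Gamma_s+3B(w_s,w_s,p_s''*Q)+3\beta\eps^2B\bigl(w_s,w_s,p_s''*C(x,\cdot)\bigr)\;,\\
I_s&=3\eps^2\int\mu_\star(y)\,C_s(x+y_1,x+y_2)\,w_s(x+y_3)\,\dd y\;,\\
m_s(\cdot,z)&=\beta\Gamma_s\,m(\cdot,z)+3B\bigl(w_s,w_s,p_s''*m(\cdot,z)\bigr)\;.
\end{align*}
The term $I_s$ is still of order three. However, $w_s=\partial_x(p_s*\theta')$, so that $EI_s=\partial_x(E\tilde I_s)+EY_s^{(2)}$ with
\begin{align*}
\tilde I_s&=3\eps^2\int\mu_\star(y)\,C_s(x+y_1,x+y_2)\,(p_s*\theta')(x+y_3)\,\dd y\;,\\
Y_s^{(2)}&=-3\eps^2\int\mu_\star(y)\,\bigl(\beta\theta'(x)C_s+\tilde C_s\bigr)(x+y_1,x+y_2)\,(p_s*\theta')(x+y_3)\,\dd y\;.
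\end{align*}
Set $Y_s=Y_s^{(1)}+Y_s^{(2)}$. For each $s$, Lemma~\ref{l:Shift} shows that $Y_s\in\CP_4$, with coefficients continuous in $s$.

For bounds that are uniform in $s$, we use only $\|\partial_y^mp_s\|_{L^1}\lesssim\jb s^{-m/2}$. Writing $w_s=p_s'*\theta'$, we get
\[
|w_s|\lesssim\delta\jb s^{-1/2}\;,\quad|p_s''*Q|\lesssim\delta^2\jb s^{-1}\;,\quad|p_s''*C(x,\cdot)|\lesssim\jb s^{-1}\;,\quad|C_s|\lesssim\jb s^{-2}\;,\quad|\tilde C_s|\lesssim\delta\jb s^{-2}\;,
\]
as well as $|b_E|+|p_s*\theta'|\lesssim\delta$. For $t\ge S$, the same bounds hold in $L^q(\Omega)$ with $\eps$ in place of $\delta$, by Proposition~\ref{p:Local}, Lemma~\ref{l:Shift}(2) and Minkowski's inequality. H\"older's inequality now gives \eqref{e:Ys}. We also obtain $|\Gamma_s|\lesssim\delta^3\jb s^{-3/2}$ and $|\tilde I_s|\lesssim\delta^3\jb s^{-2}$, and $m_s$ has size $\delta^2\jb s^{-3/2}$.

All these bounds are integrable in $s$. Integrating \eqref{e:Gamma} over $s\in[0,L]$ yields
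\[
\Gamma_0\equiv\Gamma_L+\int_0^LY_s\,\dd s\;.
\]
Finally, $|\Gamma_L|\lesssim\delta^3\eps^3\le\delta^5$, so this term can be included in $Y_\star$. \qed

\section{Stochastic estimates}\label{sec:Stoch}

\subsection{Local Gaussian approximation: proof of Proposition~\ref{p:Local}}

Conditionally on $\CF_{t_0}$, the field \eqref{e:X} is centred and Gaussian. By Proposition~\ref{p:Kernel}, its variance at $y$ is at most a multiple of
\[
\int_0^\infty\bigl(s^{-1/2}\wedge\jb y^2s^{-3/2}\bigr)\,\dd s\lesssim\jb y\;.
\]

Put $s_1=t-t_0\le S$. For $s\le s_1$, define
\[
v_s(y)=u(t_0+s,x+y)-\gamma(\vt+s)\;,\qquad\Delta_s=\theta(t_0+s,x)-\vt-s\;.
\]
Moments of these quantities are taken on $\{t_0+s\le\tau\}$. Since $|b-1|\lesssim\delta$ and $|C|\lesssim1$, the BDG inequality gives
\begin{equation}\label{e:Delta}
\|\Delta_s\|_q\lesssim\delta S\;.
\end{equation}
Together with \eqref{e:V}, this implies $\|v_s(y)\|_q\lesssim\delta S\jb y^{1/2}$.

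The phase $\vt$ is $\CF_{t_0}$-measurable and does not depend on $y$. Duhamel's formula therefore reads
\[
v_{s_1}=U(\vt,s_1)V_{t_0,x}+\int_0^{s_1}U(\vt+r,s_1-r)\Bigl(O(|v_r|^2)\,\dd r+\eps\,\sigma\bigl(\gamma(\vt+r)+v_r\bigr)\dd W\Bigr)\;.
\]
On $\{t\le\tau\}$, we may insert the indicator of $\{t_0+r\le\tau\}$ into each error term. By Lemma~\ref{l:Green}(1), the quadratic term has $L^q$ norm $O(\delta^2S^{7/2}\jb y)$. By BDG, replacing $\sigma(\gamma+v_r)$ by $\sigma(\gamma)$ costs $O(\eps\delta S^{3/2}\jb y^{1/2})$.

Next, $V_{t,x}=v_{s_1}-\phi(\vt+s_1)\Delta_{s_1}+O(\Delta_{s_1}^2)$. The constraint in \eqref{e:V} gives $\ell_{\vt+s_1}(V_{t,x})=O(\delta|\Delta_{s_1}|)$. Hence $V_{t,x}=\Pi_{\vt+s_1}v_{s_1}+O(\delta^2S^2)$ in $L^q$. Altogether,
\[
\bigl\|\one_{t\le\tau}\bigl(V_{t,x}-\Pi_{\vt+s_1}U(\vt,s_1)V_{t_0,x}-\eps X_{t,x}\bigr)(y)\bigr\|_q\lesssim\delta^2S^{7/2}\jb y\le\eps^{21/20}\jb y\;.
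\]

If $t\ge S$, Proposition~\ref{p:Kernel} and \eqref{e:V} bound the middle term by a multiple of $\delta S^{-1/4}\jb y\le\eps^{21/20}\jb y$. This proves \eqref{e:Local1}. If $t<S$, they bound it by a multiple of $[u(0)]\jb y^{1/2}\lesssim\eps^{1-\kappa/2}\jb y^{1/2}$. In both cases \eqref{e:Local2} follows, because $\eps^{1/20}\jb y^{1/2}\lesssim1$ for $|y|\le\eps^{-1/10}$. The last assertion follows from \eqref{e:Local1}, H\"older's inequality and $\delta^5=o(\eps^4)$. \qed

\subsection{Averaging: proof of Proposition~\ref{p:Average}}

Terms of order higher than $j$, and the remainder, are $o(\eps^j)$. It therefore suffices to treat a single twisted product $F$ of degree $j$. Times $r\le S$ contribute $O(\eps^{4-4\kappa}S)$, which tends to $0$.

For $r\ge S$, put $\vt_r=\theta(r-S,x)+S$ and $\tilde F_r=\one_{r-S\le\tau}F(\vt_r,X_{r,x})$. These variables have bounded moments. By \eqref{e:Local1} and \eqref{e:Delta},
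\[
\sup_{r\ge S,\,x}\ \bigl\|\one_{r\le\tau}\bigl(\eps^{-j}F(r,x)-\tilde F_r\bigr)\bigr\|_2\longrightarrow0\;.
\]
By Cauchy--Schwarz, the interval $(\tau,\tau+S]$ contributes $O(\eps^2\sqrt S)$ to $\eps^4\int|\tilde F_r|\,\dd r$ in expectation. We may therefore replace $\one_{r\le\tau}\eps^{-j}F$ by $\tilde F_r$.

We have $\E[\tilde F_r\,|\,\CF_{r-S}]=\one_{r-S\le\tau}\,g_\eps(\vt_r)$ for a deterministic function $g_\eps$ on $\bS$. Given $\vt_r=\vt$, Proposition~\ref{p:Kernel} shows that the conditional covariance of $X_{r,x}(y)$ and $X_{r,x}(\bar y)$ converges, uniformly in $\vt$, to
\[
\int_0^\infty\!\!\int_\R\CK(\vt-s,s;y,z)\,a(\gamma(\vt-s))\,\CK(\vt-s,s;\bar y,z)^{\mathsf T}\,\dd z\,\dd s\;.
\]
It is also bounded by a multiple of $\jb y^{1/2}\jb{\bar y}^{1/2}$. By Wick's formula and dominated convergence, $g_\eps$ converges uniformly to a continuous function $g$. We set $\av(F)=\overline g$.

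The variables $\tilde F_r-\E[\tilde F_r\,|\,\CF_{r-S}]$ are orthogonal at times more than $S$ apart. Their integral, multiplied by $\eps^4$, is thus $O(\eps^2\sqrt S)$ in $L^2$. By \eqref{e:Delta}, it only remains to average $g(\theta(r,x))$ over $r\le t\wedge\tau$. Cut this range into intervals of length $\omega$. On each complete interval, the argument for \eqref{e:Delta} shows that $\theta$ advances at unit speed up to an error $O(\delta)$ in $L^q$. So the integral of $g(\theta)$ over it is $\omega\overline g+o(1)$ in $L^1$, uniformly. \qed

\subsection{The initial layer: proof of Lemma~\ref{l:Layer}}\label{sec:Layer}

Put $\delta_0=\eps^{1-\kappa/8}$, fix $x$ and let $\vt=h_0(\eps^2x)$. Along trajectories issued from a compact subset of $\CB$, the Jacobian of $f$ differs from a time shift of $J$ by $O(e^{-ct})$. Since $\hat U(\cdot,\cdot,0)$ is bounded, Gronwall's lemma bounds the derivative of the ODE flow uniformly in time. Hence $|z(t,x+y)-z(t,x)|\lesssim\delta_0\jb y^{1/2}$.

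The function $v(t,y)=u(t,x+y)-z(t,x)$ satisfies
\[
\partial_tv=Dv''+J(\vt+t)v+O\bigl(e^{-ct}|v|+|v|^2\bigr)+\eps\sigma(u)\xi\;.
\]
Write Duhamel's formula with $U(\vt,\cdot)$ and evaluate it at $y=0$. The stochastic term has $L^q$ norm $O(\eps t_1^{1/4})$. So, with high probability, it is at most $\delta_0$ at all points $(t,x)$ of any given polynomial grid.

Let $e(t)=\delta_0t_1+\sup_{s\le t}\|u(s)-z(s)\|_\infty$. Then $|v(s,y)|\lesssim e(s)+\delta_0\jb y^{1/2}$. By Lemma~\ref{l:Green}(1) and \eqref{e:Crude}, with high probability
\[
e(t)\lesssim\delta_0t_1+\int_0^t\bigl(e^{-cs}e(s)+e(s)^2\bigr)\,\dd s\qquad\text{for all }t\le t_1\;.
\]
As long as $e\le1/t_1$, Gronwall's lemma gives $e\lesssim\delta_0t_1$. By continuity, this bound holds up to time $t_1$. Since $\delta_0t_1=o(\eps^{1-\kappa/2})$, the lemma follows. \qed

\section{Convergence of the phase}\label{sec:Conv}

We now put the three estimates together. Let $P_t=e^{\nu t\partial_x^2}$ on $\T_L$.

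\begin{proof}[Proof of Theorem~\ref{t:Main}]
\emph{Step 1: the mild formulation.}
Define
\begin{equation}\label{e:Zhat}
\hat Z_t=P_{t+1}\CH\bigl(h_0(\eps^2\cdot)\bigr)+\int_0^tP_{t+1-s}\bigl(\eps^4\mathsf a_s\,\dd s+\eps\,\mathsf M_s\,\dd W_s\bigr)\;,
\end{equation}
where $\mathsf a_s=\one_{S\le s\le\tau}\,\eps^{-4}EY$ and $\mathsf M_s$ is the operator with kernel $\one_{s\le\tau}E(m+\tilde m)$.

Test \eqref{e:Z} against the kernel of $P_{t+1-s}$. Its $m$-th derivative has $L^1$ norm $O((t+1-s)^{-m/2})$. The terms with $A_1$ and $A_3$ therefore contribute $O(\delta|\log\eps|)$ and $O(\delta^3\eps^{-2})$. The part of $EY$ with $s\le S$ contributes $O(\delta^4S)$. Moreover $P_1Z=\CH(\eta)+O(\delta)$, because $|\theta'|\lesssim\delta$. Hence
\begin{equation}\label{e:Close}
\sup_{t\le\tau}\|\CH(\eta_t)-\hat Z_t\|_\infty\lesssim\eps^{1-3\kappa}\;.
\end{equation}

By \eqref{e:Ys} and Proposition~\ref{p:Local}, all moments of $\mathsf a_s(x)$ are bounded. The operator norm of $\mathsf M_s$ on $L^2$ is bounded as well. The usual $L^1$ and $L^2$ bounds on increments of the heat kernel, together with BDG, show that the integral $I$ in \eqref{e:Zhat} satisfies
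\begin{equation}\label{e:Incr}
\|I(t,x)-I(\bar t,\bar x)\|_q\lesssim\eps\bigl(|x-\bar x|^{1/2}+|t-\bar t|^{1/4}\bigr)\qquad\text{for }t,\bar t\le T\eps^{-4}\;.
\end{equation}
In particular, $\CZ^\eps(t,x)=\hat Z(\eps^{-4}t,\eps^{-2}x)$ is tight in $\CC([0,T]\times\T)$.

\medskip\noindent\emph{Step 2: the solution stays near the orbit.}
We claim that \eqref{e:Local2} holds for all $y$. Let $|y|\ge\eps^{-1/10}$. The inverse of $\CH$ is Lipschitz on $\CH([-R,R])$, so \eqref{e:Close} gives
\[
|V_{t,x}(y)|\lesssim|V_{t,x+y}(0)|+|\hat Z_t(x+y)-\hat Z_t(x)|+\eps^{1-3\kappa}\;.
\]
The first term is $O(\delta)$. Thus the first and last terms are $O(\eps|y|^{1/2})$. The middle term has $L^q$ norm $O(\eps^{1-\kappa/2}|y|^{1/2})$, by \eqref{e:Incr} and the regularity of $h_0$. This proves the claim.

By Markov's inequality with $q$ large, with high probability $|V_{t,x}(y)|\le\eps^{1-3\kappa/4}\jb y^{1/2}$ at all points of any given polynomial grid with $t\le\tau$ and $|y|\le L$. By \eqref{e:Crude}, we conclude that with high probability
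\begin{equation}\label{e:NoExit}
\sup_{t\le\tau}\,[u(t)]<\delta\;.
\end{equation}

\medskip\noindent\emph{Step 3: the constant $c_2$.}
On the event \eqref{e:NoExit}, either $\tau=T\eps^{-4}$ or $\|\eta_\tau\|_\infty=R$. By \eqref{e:Close} and tightness, $\liminf_{\eps\to0}\E[\eps^4\tau]>0$. Proposition~\ref{p:Average} and \eqref{e:Ys} then imply that $|\av(Y_s)|\lesssim\jb s^{-3/2}$. So
\[
c_2=\av(Y_\star)+\int_0^\infty\av(Y_s)\,\dd s
\]
is finite, and it depends only on the model. By dominated convergence in $s$,
\begin{equation}\label{e:AverageY}
\sup_{t,x}\ \E\Bigl|\eps^4\int_0^{t\wedge\tau}\bigl(\eps^{-4}Y(r,x)-c_2\bigr)\,\dd r\Bigr|\longrightarrow0\;.
\end{equation}

\medskip\noindent\emph{Step 4: the martingale problem.}
Let $g_R(z)=1+\beta z$ on the interval $\CH([-R,R])$, extended continuously by constants outside it. Since $E=1+\beta\CH(\eta)$, \eqref{e:Close} gives $E=g_R(\hat Z)+o(1)$ uniformly on $\{t\le\tau\}$.

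For $s>\tau$, we now redefine the forcing in \eqref{e:Zhat} by $\mathsf a_s=c_2g_R(\hat Z_s)$ and $\mathsf M_s\,\dd W=\varsigma g_R(\hat Z_s)\,\dd W_1$, where $W_1$ is the first component of $W$. This is a well-posed equation with bounded Lipschitz coefficients. It does not change $\hat Z$ before time $\tau$, and \eqref{e:Incr} remains valid.

Let $\varphi\in\CC^\infty(\T)$ and $\varphi_\eps=P_1[\varphi(\eps^2\cdot)]$. Recall that $|\theta'|\lesssim\delta$, that $\int\ell(\vt,y)\,\dd y=\psi(\vt)$, and that $\tilde m$ has size $\delta$. From \eqref{e:ThetaT} we get, for $t\le\tau$,
\[
\int_{\T_L}\varphi_\eps(x)E(x)(m+\tilde m)(x,z)\,\dd x=\varphi(\eps^2z)\,E(z)\,\bigl(\psi\sigma(\gamma)\bigr)(\theta(z))+O(\delta)\;.
\]
By Proposition~\ref{p:Average} with $j=0$, the time averages of $|\psi\sigma(\gamma)|^2(\theta)$ converge to $\varsigma^2$.

Since $\CZ^\eps$ is tight, $g_R(\CZ^\eps)$ can be approximated, uniformly and in probability, by functions that are piecewise constant in macroscopic time. Both this average and \eqref{e:AverageY} therefore remain valid after multiplication by powers of $g_R(\CZ^\eps)$ and integration in space. Write $(\cdot,\cdot)$ for the scalar product of $L^2(\T)$. For each $t\le T$ we obtain
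\begin{gather*}
(\CZ^\eps_t-\CZ_0^\eps,\varphi)-\int_0^t\Bigl(\nu(\CZ_s^\eps,\varphi'')+c_2\bigl(g_R(\CZ_s^\eps),\varphi\bigr)\Bigr)\dd s=M_t^\eps+o(1)\;,\\
[M^\eps,M^\eps]_t=\varsigma^2\int_0^t\bigl(g_R(\CZ_s^\eps)^2,\varphi^2\bigr)\,\dd s+o(1)\;.
\end{gather*}
Here $M^\eps$ is a continuous martingale with uniformly bounded quadratic variation. The errors tend to $0$ in probability and have bounded moments.

Every limit point of $\CZ^\eps$ thus solves the martingale problem for
\begin{equation}\label{e:Limit}
\partial_t\CZ=\nu\partial_x^2\CZ+c_2\,g_R(\CZ)+\varsigma\,g_R(\CZ)\,\xi\;,\qquad\CZ_0=\CH(h_0)\;.
\end{equation}
On an extension of the probability space, a continuous solution of this martingale problem solves the equation with some white noise \cite{KS88}. Equations with Lipschitz coefficients have a unique solution \cite{Wal86}. Hence $\CZ^\eps$ converges in law to the solution $\CZ$ of \eqref{e:Limit}.

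\medskip\noindent\emph{Step 5: removing the cutoff.}
Let $h$ solve \eqref{e:KPZ} with the noise of \eqref{e:Limit}, and let $\Omega_R$ be the event that $|h+c_2t|<R-1$ on $[0,T]\times\T$. On $\Omega_R$ we have $\CZ=\CH(h+c_2t)$. Since $h$ is continuous, $\mathbb P(\Omega_R)\to1$ as $R\to\infty$.

By Step 4, the probability that $\CZ^\eps$ takes all its values in $\CH((-R+1,R-1))$ has lower limit at least $\mathbb P(\Omega_R)$. On this event, \eqref{e:Close} excludes $\|\eta_\tau\|_\infty=R$ for small $\eps$. If \eqref{e:NoExit} also holds, then $\tau=T\eps^{-4}$. In that case $u$ stays within distance $\delta$ of the orbit, $\Theta(u)=\theta+O(\delta)$, and
\[
h^\eps(t,x)=\CH^{-1}\bigl(\CZ^\eps(t,x)\bigr)-c_2t+O(\eps^{1-3\kappa})
\]
uniformly on $[0,T]\times\T$. Letting first $\eps\to0$ and then $R\to\infty$ completes the proof.
\end{proof}

\appendix

\section{Bounds on the Green's function}

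\begin{proof}[Proof of Lemma~\ref{l:Green}]
We have $|e^{-rD}|\lesssim e^{-cr}$ for $r\ge0$. Duhamel's formula and Gronwall's lemma give $|\hat U(\vt,s,k)|\lesssim e^{Cs-csk^2}$. Derivatives of $\hat U$ are iterated time integrals of products of $\hat U$, with insertions of $kD$, of $D$, or of derivatives of $J$. Hence
\begin{equation}\label{e:Fourier}
|\partial_k^m\partial_\vt^i\hat U(\vt,s,k)|\lesssim s^{m/2}\jb s^i\,e^{Cs-csk^2/2}\;.
\end{equation}
For $s\le1$, the functions $k\mapsto\partial_\vt^i\hat U(\vt,s,k/\sqrt s)$ are thus bounded in Schwartz space. This gives (1) for $s\le1$. The smoothness statement in (1) also follows from \eqref{e:Fourier}.

For large $|k|$, \eqref{e:Fourier} gives decay at rate $e^{-csk^2/4}$. On a compact set of non-zero $k$, the monodromy matrix is smooth and has spectral radius less than one. Its powers, and their derivatives, therefore decay exponentially, uniformly on that set. On the support of $\chi$, the same is true for the monodromy matrix multiplied by $1-\phi_k\psi_k$. The remaining part of $\hat U$ is $e^{s\Lambda(k)}\phi_k(\vt+s)\psi_k(\vt)$, whose derivatives grow polynomially in $s$. This proves (3).

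For $s\ge1$, it follows that
\[
\hat U-\chi e^{s\Lambda}\phi_k(\vt+s)\psi_k(\vt)=(1-\chi)\hat U+\chi\hat U(1-\phi_k\psi_k)
\]
is exponentially small in every Schwartz seminorm. Since $\Lambda(k)\le-\nu k^2/2$ on the support of $\chi$, the functions $\hat p_s(k/\jb s^{1/2})$ are bounded in Schwartz space. This gives the bounds on $p_s$. Finally, $\phi_k(\vt+s)\psi_k(\vt)-\phi(\vt+s)\psi(\vt)=O(k^2)$, which gains a factor $s^{-1}$ after the same rescaling. This proves (2), and with it (1) for $s\ge1$.
\end{proof}

\begin{thebibliography}{BGHJM90}
\small

\bibitem[AM22]{AM22} Z.~P.~Adams and J.~MacLaurin. The isochronal phase of stochastic PDE and integral equations: metastability and other properties. arXiv:2210.10681.

\bibitem[ASCDT15]{ASCDT15} E.~Altman, L.~M.~Sieberer, L.~Chen, S.~Diehl and J.~Toner. Two-dimensional superfluidity of exciton polaritons requires strong anisotropy. \emph{Phys. Rev. X} \textbf{5} (2015), 011017.

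\bibitem[BG97]{BG97} L.~Bertini and G.~Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} \textbf{183} (1997), 571--607.

\bibitem[BGHJM90]{BGHJM90} C.~H.~Bennett, G.~Grinstein, Y.~He, C.~Jayaprakash and D.~Mukamel. Stability of temporally periodic states of classical many-body systems. \emph{Phys. Rev. A} \textbf{41} (1990), 1932.

\bibitem[CM18]{CM18} G.~Cannizzaro and K.~Matetski. Space-time discrete KPZ equation. \emph{Comm. Math. Phys.} \textbf{358} (2018), 521--588.

\bibitem[dR24]{dR24} B.~de Rijk. Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\rm ub}$-perturbations. \emph{Arch. Ration. Mech. Anal.} \textbf{248} (2024).

\bibitem[DSSS09]{DSSS09} A.~Doelman, B.~Sandstede, A.~Scheel and G.~Schneider. The dynamics of modulated wave trains. \emph{Mem. Amer. Math. Soc.} \textbf{199} (2009), no.~934.

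\bibitem[DT16]{DT16} A.~Dembo and L.-C.~Tsai. Weakly asymmetric non-simple exclusion process and the Kardar--Parisi--Zhang equation. \emph{Comm. Math. Phys.} \textbf{341} (2016), 219--261.

\bibitem[Fon22]{Fon22} Q.~Fontaine et al. Kardar--Parisi--Zhang universality in a one-dimensional polariton condensate. \emph{Nature} \textbf{608} (2022), 687--691.

\bibitem[GHM22]{GHM22} A.~Gerasimovics, M.~Hairer and K.~Matetski. Directed mean curvature flow in noisy environment. arXiv:2201.08807.

\bibitem[GMSB93]{GMSB93} G.~Grinstein, D.~Mukamel, R.~Seidin and C.~H.~Bennett. Temporally periodic phases and kinetic roughening. \emph{Phys. Rev. Lett.} \textbf{70} (1993), 3607.

\bibitem[GPS18]{GPS18} G.~Giacomin, C.~Poquet and A.~Shapira. Small noise and long time phase diffusion in stochastic limit cycle oscillators. \emph{J. Differential Equations} \textbf{264} (2018), 1019--1049.

\bibitem[Guc75]{Guc75} J.~Guckenheimer. Isochrons and phaseless sets. \emph{J. Math. Biol.} \textbf{1} (1975), 259--273.

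\bibitem[HMW25]{HMW25} R.~Huang, K.~Matetski and H.~Weber. Scaling limit of a weakly asymmetric simple exclusion process in the framework of regularity structures. arXiv:2505.00621.

\bibitem[HQ18]{HQ18} M.~Hairer and J.~Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} \textbf{6} (2018), e3.

\bibitem[HSAD15]{HSAD15} L.~He, L.~M.~Sieberer, E.~Altman and S.~Diehl. Scaling properties of one-dimensional driven-dissipative condensates. \emph{Phys. Rev. B} \textbf{92} (2015), 155307.

\bibitem[KPZ86]{KPZ86} M.~Kardar, G.~Parisi and Y.-C.~Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} \textbf{56} (1986), 889--892.

\bibitem[KS88]{KS88} N.~Konno and T.~Shiga. Stochastic partial differential equations for some measure-valued diffusions. \emph{Probab. Theory Related Fields} \textbf{79} (1988), 201--225.

\bibitem[Kur84]{Kur84} Y.~Kuramoto. \emph{Chemical Oscillations, Waves, and Turbulence}. Springer, 1984.

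\bibitem[MS04]{MS04} I.~Melbourne and G.~Schneider. Phase dynamics in the complex Ginzburg--Landau equation. \emph{J. Differential Equations} \textbf{199} (2004), 22--46.

\bibitem[Mue91]{Mue91} C.~Mueller. On the support of solutions to the heat equation with noise. \emph{Stochastics Stochastics Rep.} \textbf{37} (1991), 225--245.

\bibitem[PSV77]{PSV77} G.~C.~Papanicolaou, D.~Stroock and S.~R.~S.~Varadhan. Martingale approach to some limit theorems. In \emph{Papers from the Duke Turbulence Conference}, Duke University, 1977.

\bibitem[Sha85]{Sha85} J.~Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.} \textbf{38} (1985), 685--696.

\bibitem[SSSU12]{SSSU12} B.~Sandstede, A.~Scheel, G.~Schneider and H.~Uecker. Diffusive mixing of periodic wave trains in reaction-diffusion systems. \emph{J. Differential Equations} \textbf{252} (2012), 3541--3574.

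\bibitem[Wal86]{Wal86} J.~B.~Walsh. An introduction to stochastic partial differential equations. In \emph{Lecture Notes in Math.} \textbf{1180}, 265--439. Springer, 1986.

\bibitem[Yan24]{Yan24} K.~Yang. KPZ equation from ASEP plus general speed-change drift. arXiv:2409.10513.

\end{thebibliography}

\end{document}
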